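\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb R}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jD}[1]{\langle D_v\rangle_{#1}}
\newcommand{\nn}[1]{[\![#1]\!]}
\newcommand{\N}{\mathsf N}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\tchi}{\tilde\chi}

\title{The Bernoulli property of hard balls in a box}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a gas of elastic hard balls in a box is completely hyperbolic and Bernoulli, in every dimension at least two and for any number of balls, masses and radii, unless the balls split into two groups that never meet. The same holds in every convex polytope, and for every irreducible cylindric billiard with transversal corners and a curved face.\par
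A neutral direction of the flow gives rise to a nonconstant first integral. An energy identity rules out such integrals.
\end{abstract}
\maketitle

\section{Introduction}

\begin{theorem}\label{thm:balls}
Let $N\ge2$ hard balls with arbitrary positive masses and radii move in a compact convex polytope in $\R^\nu$, $\nu\ge2$, colliding elastically with each other and with the walls. Fix a connected component of the open configuration space in which the balls cannot be divided into two groups that never collide with each other. Then the flow on each surface of positive energy is completely hyperbolic, and it is Bernoulli with respect to Liouville measure.
\end{theorem}

This is the Boltzmann--Sinai hypothesis for a gas in a container, in the strong form that includes mixing. Complete hyperbolicity means that, almost everywhere on the energy surface, only the flow direction has Lyapunov exponent zero. A Bernoulli flow is a Kolmogorov flow, so it is mixing of all orders and has countable Lebesgue spectrum. The assumption on collisions is necessary, because a group of balls that never meets the others conserves its energy. It holds for small radii, but we impose no bound on the density.

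The theorem is a case of a statement about billiards. A \emph{scatterer} in $\R^d$, $d\ge 2$, is a closed half-space or a solid cylinder $\{|P_Lx-x_0|\le r\}$. Here $P_L$ is the orthogonal projection onto a subspace $L$ of dimension at least two, called the \emph{base}. A \emph{cylindric table} $Q$ is a connected component of the complement of a locally finite family of scatterers. Either $Q$ is bounded, or the family is periodic and $Q$ is taken in the quotient torus. Throughout, the corners are assumed \emph{transversal}: where the boundaries of two scatterers meet in $\overline Q$, their normals are not parallel.

A boundary point is \emph{regular} if it lies on only one scatterer. The table has a \emph{curved face} if some regular point lies on a cylinder. It is \emph{irreducible} if there is no subspace $0\ne E\ne\R^d$ such that every normal at a regular point lies in $E$ or in $E^\perp$.

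\begin{theorem}\label{thm:main}
The billiard flow in an irreducible cylindric table with a curved face is completely hyperbolic and Bernoulli.
\end{theorem}

Both hypotheses are needed. In a reducible table $|P_Ev|$ is conserved, and without a curved face every exponent vanishes. For tables in a torus bounded by cylinders, Theorem~\ref{thm:main} is the Erd\H otarcsa conjecture of Sim\'anyi and Sz\'asz \cite{SS00,Sim15}, including its assertions of hyperbolicity and of the Bernoulli property, in the case of transversal corners. We do not treat tangent scatterers, and we obtain no rate of mixing.

Sinai formulated the hypothesis in 1963 \cite{Sinai63} and proved it for two discs on a torus \cite{Sinai70}. Sinai and Chernov \cite{SC87} established a local ergodic theorem for semi-dispersing billiards, which was refined in \cite{KSS90,BCST02}. It assumes hyperbolicity, together with a condition on singular orbits known as the Ansatz. On a torus, hyperbolicity was proved for typical parameters by Sim\'anyi and Sz\'asz \cite{SS99} and for all parameters by Sim\'anyi \cite{Sim02}, who later completed the proof of ergodicity \cite{Sim13}. These works rely on conservation of momentum, which walls destroy. In a container, the case of two balls was settled by Sim\'anyi \cite{Sim99} for a box and by B\'alint and Troubetzkoy \cite{BT04} for integrable polygons. The Erd\H otarcsa conjecture was proved for orthogonal cylinders \cite{Szasz94} and for disjoint ones \cite{Sim04}. See \cite{Sim15,Szasz17} for surveys.

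We reverse the classical order and deduce hyperbolicity from ergodicity. The model is the theorem of Ballmann, Brin and Eberlein \cite{BBE85} that higher rank produces first integrals of the geodesic flow in nonpositive curvature. Complete flats are not available in a billiard with corners, and we construct the integrals by a local argument.

Ergodicity must then be proved without hyperbolicity. Our starting point is the theorem of F.~Rodriguez Hertz, J.~Rodriguez Hertz and Wu \cite{RHRHW} on nonpositively curved surfaces. They regularize an invariant indicator, apply the Guillemin--Kazhdan identity \cite{GK80}, and estimate the resulting commutators. Lefeuvre \cite{Lef26} applied that identity to the same indicator. In \cite{RHRHW} the commutators are small because curvature vanishes on the support of the function. Nothing of the kind holds here, and we control them by a second, bounded, monotone quantity. For corners we use the device by which OpenAI \cite{OpenAI26}, building on Forni and Moll \cite{FM25}, proved ergodicity of irrational triangles: orbits passing within $\delta$ of a singularity are removed for a time of order $1/\delta$, and weak limits are taken.

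Our energy identity is a version of the Pestov identity with a reflecting boundary \cite{IS16,IP22}. A similar multiplier occurs in the averaging lemmas of Jabin, Lin and Tadmor \cite{JLT22}. The monotonicity behind it is that of invariant cone fields \cite{Woj85}. We also use the positive commutator argument of Putnam and Kato \cite{Kato68} and the modules of vector fields of \cite{HMV04}.

\subsection*{Disclosure of AI assistance}
This paper, including its proofs, was produced by an AI model. It has not been refereed.

\section{Outline of the proof}

\subsection{Goal and strategy}
Write $g^t$ for the billiard flow and $R_n$ for the reflection with unit normal $n$. At the boundary, $n$ points into $Q$. In free flight a tangent vector $(\delta x,\delta v)$ becomes $(\delta x+t\,\delta v,\delta v)$. At a collision with incoming velocity $v$,
\begin{equation}\label{eq:kick}
(\delta x,\delta v)\longmapsto\bigl(R_n\delta x,\ R_n(\delta v+\Theta\,\delta x)\bigr).
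\end{equation}
On a half-space $\Theta=0$. On a cylinder with base $L$ and radius $r$,
\begin{equation}\label{eq:Theta}
\Theta=\frac2{r|v\cdot n|}\sum_k\Omega_k\otimes\Omega_k,\qquad \Omega_k=(v\cdot n)e_k-(v\cdot e_k)n,
\end{equation}
where $(e_k)$ is an orthonormal basis of $L\cap n^\perp$. The vectors $\Omega_k$ span $L\cap v^\perp$.

An orbit is \emph{regular} if it is defined for all time and has only nontangential collisions at regular points. Almost every orbit is regular (Lemma~\ref{lem:cut}). Carry a vector $w\in\R^d$ along such an orbit by reflecting it together with the velocity. It is \emph{neutral} if $\Theta w=0$ at every collision, that is, if $P_Lw\in\R P_Lv$ at every collision with a cylinder. The orbit is \emph{sufficient} if only the multiples of $v$ are neutral. We quote the following result from the theory of semi-dispersing billiards. It is applied in this form in \cite{SS99,Sim02}.

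\begin{theorem}[\cite{SC87,KS86,CH96,OW98}]\label{thm:cited}
If almost every orbit is sufficient, then the flow is completely hyperbolic, its ergodic components have positive measure, and it is Bernoulli on each of them.
\end{theorem}

Theorem~\ref{thm:main} will follow from this and from the next two statements.

\begin{theorem}\label{thm:rank}
If the flow in a cylindric table with a curved face is ergodic, then almost every orbit is sufficient.
\end{theorem}

\begin{theorem}\label{thm:parallel}
In any cylindric table, a bounded measurable invariant function agrees almost everywhere with a function of the velocity alone.
\end{theorem}

\subsection{A first integral from neutral vectors}
For an ergodic flow, the neutral spaces form a smooth field near almost every point. Differentiating a neutral vector with respect to the velocity gives a matrix whose eigenvalues are conserved. At a collision with a cylinder, the ratio of $P_Lw$ to $P_Lv$ is one of these eigenvalues. This ratio changes when $v$ is turned inside the neutral space. Ergodicity leaves no room for such a turn. Section~\ref{sec:neutral} gives the details.

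\subsection{The energy and its regularization}
Let $X$ generate the flow. We write covectors as $\eta\cdot dv-\xi\cdot dx$, so that $\eta$ and $\xi$ are the symbols of $D_v=-i\nabla_v$ and $-D_x=i\nabla_x$. Since the flow is symplectic, it transports $(\eta,\xi)$ like $(\delta x,\delta v)$. Hence $\xi\cdot\eta/|\eta|$ increases along orbits. In Section~\ref{sec:energy} this becomes an identity that bounds an average of $\nabla_x\phi$ by a pairing of $X\phi$ with $\phi$. A smooth invariant function with compact support away from the singularities would therefore be independent of $x$.

Given a rough invariant function, we first cut it off at distance $\delta$ from the singularities (Section~\ref{sec:cells}). We then damp the frequencies at which $|\xi\cdot\eta|/|\eta|$ exceeds $1/h$, where $h=\delta/\Lambda$. This destroys invariance. The damage is measured by the amount of $L^2$ mass that crosses the threshold in unit time. That amount is $O(\delta)$, because a bounded increasing function of $\xi\cdot\eta/|\eta|$ is still almost monotone as an operator (Section~\ref{sec:monotone}).

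\subsection{The two limits}
In Section~\ref{sec:error} we pair the error with a test function. The result is bounded by the energy of the test function at high frequencies, plus a term of order $\Lambda^{-1/6}$. Testing against the regularized function itself shows that its weak limits have finite energy. Testing against such a limit, and letting $\delta\to0$ and then $\Lambda\to\infty$, shows that this energy is zero (Section~\ref{sec:completion}).

The constants in $\lesssim$ and $\asymp$ depend only on the table. The letter $M$ denotes constants that may also depend on $\Lambda$ and on a parameter $c$, but not on $\delta$.

\section{Neutral vectors and first integrals}\label{sec:neutral}

We prove Theorem~\ref{thm:rank}. All speeds are allowed in this section. Let $\cN(z)$ be the space of neutral vectors at $z=(x,v)$. It does not depend on the speed, and by ergodicity its dimension equals a constant $k$ almost everywhere. Call $z$ \emph{typical} if its orbit is regular and $\dim\cN(z)=k$. At a collision we use the incoming vector, and we take derivatives by continuing the incoming lines through the boundary.

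\subsection{Smoothness of the neutral space}

\begin{claim}\label{cl:smooth}
Near a typical point $(x,v)$, the field $\cN$ agrees almost everywhere with a smooth field of $k$-planes. This smooth field takes the value $\cN(x,v)$ at $(x,v')$ whenever $v'\in\cN(x,v)$ is close to $v$.
\end{claim}

\begin{proof}
Finitely many collisions already define $\cN(x,v)$. For $z'$ near $(x,v)$, let $\cN'(z')$ be the space of vectors that are neutral at the corresponding collisions. It is the kernel of a linear map depending smoothly on $z'$, so its dimension is upper semicontinuous. The dimension is thus at most $k$ nearby. It is at least $k$ on a dense set, since $\cN'\supset\cN$. Hence it equals $k$, the field $\cN'$ is smooth, and $\cN'=\cN$ almost everywhere.

Now follow $(x,v)$ and $(x,v')$ through these collisions, in both time directions. Suppose that before a collision their positions and velocities differ by vectors of $\cN$. On a cylinder, their projections to the base then run along the same line, so they collide with the same normal $n$. The same is trivially true on a half-space. The difference of the collision points lies in $\cN\cap n^\perp$ and is fixed by $R_n$. So the assumption persists after the collision. By induction, the two orbits have the same normals and the same lines $\R P_Lv$, and therefore the same space $\cN'$.
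\end{proof}

From now on $\cN$ denotes the smooth field. By continuity, it is carried into itself, and consists of neutral vectors, along all orbits near a given segment of a typical orbit.

\subsection{A conserved polynomial}
For $w\in\cN(z)$, extend $w$ to a smooth section of $\cN$ and define
\[
C_w:\cN^\perp\to\cN^\perp,\qquad C_w\,\delta v=P_{\cN^\perp}(\partial_vw)\,\delta v,\qquad p_z(\lambda,w)=\det(\lambda-C_w).
\]
The map $C_w$ is linear in $w$ and does not depend on the extension. Also $C_v$ is the identity.

\begin{claim}\label{cl:poly}
For almost every $z$, the polynomial $p_z$ is constant along the orbit, when $w$ is carried by the reflections.
\end{claim}

\begin{proof}
Take a section $w$ near $z$ and carry it along the flow. By \eqref{eq:kick} and $\Theta w=0$, the one-forms $w\cdot dx$ and $w\cdot dv$ are both preserved at collisions. In free flight the second is preserved and the first increases by $t\,w\cdot dv$. Thus $\omega_w=d(w\cdot dx)$ satisfies
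\begin{equation}\label{eq:forms}
(g^t)^*\omega_w=\omega_w+t\,d(w\cdot dv).
\end{equation}
The form $\omega_v$ is the invariant symplectic form. The subspace $\cN^\perp\times\cN^\perp$ is invariant under $Dg^t$, because the symmetric map $\Theta$ takes its values in $\cN^\perp$. On this subspace, $\lambda\omega_v-\omega_w$ vanishes on pairs of vectors with $\delta x=0$, and it pairs $\delta v$ with $\delta x$ through $\lambda-C_w$. Therefore
\[
(\lambda\omega_v-\omega_w)^{d-k}=p_z(\lambda,w)\,\omega_v^{d-k}\quad\text{on }\cN^\perp\times\cN^\perp.
\]
By \eqref{eq:forms}, $p_{g^tz}$ is a polynomial in $t$. If it is not constant, then $\max_{|\lambda|,|w|\le1}|p_{g^tz}(\lambda,w)|\to\infty$ as $t\to\infty$. By Poincar\'e recurrence, this happens only on a null set.
\end{proof}

\subsection{The neutral space is a line}
There are at most $d-k$ linear forms $\ell$ on $\cN(z)$ such that $\lambda-\ell(w)$ divides $p_z$. By Claim~\ref{cl:poly}, the set of their norms is a first integral. By ergodicity, it equals a fixed finite set $\Sigma$ for almost every unit vector $z$.

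Consider a typical collision with a cylinder, which exists since there is a curved face. At this and all nearby collisions, define a linear form $\ell$ on $\cN$ by
\[
P_Lw=\ell(w)P_Lv.
\]
Choose $0\ne e\in L\cap v^\perp$. Then $e\in\cN^\perp$. Differentiate the last equation in $v$, keeping the collision point fixed, and take the scalar product with $e$. We get $e\cdot C_w\delta v=\ell(w)\,e\cdot\delta v$. So $\ell(w)$ is an eigenvalue of $C_w$ for every $w$, and $\lambda-\ell(w)$ divides $p_z$. It follows that $|\ell|\in\Sigma$ at almost every nearby collision of unit speed. Being continuous, $|\ell|$ is locally constant on these collisions.

Suppose $k\ge2$. Take a unit vector $w\in\cN$ orthogonal to $v$, and replace $v$ by $v'=(v+tw)/\sqrt{1+t^2}$ for small $t$. By Claim~\ref{cl:smooth}, $\cN$ does not change, and $\ell$ is replaced by $\ell/\ell(v')$. Its norm becomes
\[
|\ell|\,\frac{\sqrt{1+t^2}}{1+t\,\ell(w)},
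\]
which is not constant in $t$. This contradiction proves $k=1$, and Theorem~\ref{thm:rank}.

\section{The energy identity}\label{sec:energy}

Let $\mathcal P$ be obtained from $\overline Q\times(\R^d\setminus0)$ by deleting the nonregular boundary points and the tangential vectors, and identifying $v$ with $R_nv$ over the boundary. Flow boxes make $\mathcal P$ a smooth manifold on which $X=v\cdot\nabla_x$ is smooth. All $L^2$ norms refer to the invariant measure $dx\,dv$.

For $K\ge1$ put $\langle\eta\rangle_K=(K^2+|\eta|^2)^{1/2}$. Let $A_K$ be the operator with symbol $\xi\cdot\eta/\langle\eta\rangle_K$. It is local in $x$. Define
\begin{multline}\label{eq:C}
\cC_K(\phi)=K^2\|\jD K^{-3/2}\nabla_x\phi\|^2+\|\jD K^{-3/2}(D_x\wedge D_v)\phi\|^2\\
+\sum_k\int_{\partial Q}r^{-1}\|\jD K^{-1/2}\,\Omega_k\cdot\nabla_v\phi\|_{L^2_v}^2,
\end{multline}
where the last integral is over the curved faces.

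\begin{proposition}\label{prop:energy}
For real $\phi\in C^2_c(\mathcal P)$ we have $-2\ip{X\phi}{A_K\phi}=\cC_K(\phi)$.
\end{proposition}

\begin{proof}
Let $\psi(x,\eta)$ be the unitary Fourier transform of $\phi$ in $v$, and let $y=\eta/\langle\eta\rangle_K$. Then
\[
\ip{X\phi}{A_K\phi}=\operatorname{Re}\int(\nabla_x\cdot\nabla_\eta\psi)\,y\cdot\nabla_x\overline\psi.
\]
Integrating by parts once in $\eta$ and twice in $x$ reproduces this integral with the opposite sign, and gives
\[
-2\ip{X\phi}{A_K\phi}=\int\partial_\eta y(\nabla_x\psi,\nabla_x\overline\psi)
-\operatorname{Re}\sum_k\int_{\partial Q\times\R^d}\langle\eta\rangle_K^{-1}\,\partial_{x_k}\psi\,\overline{O_k\psi}.
\]
Here $k$ runs over an orthonormal frame of $\partial Q$, and $O_k=\eta_n\partial_{\eta_k}-\eta_k\partial_{\eta_n}$. Since $\partial_\eta y(\xi,\xi)=(K^2|\xi|^2+|\xi\wedge\eta|^2)\langle\eta\rangle_K^{-3}$, the interior integral gives the first two terms of \eqref{eq:C}.

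On the boundary $\psi(x,\eta)=\psi(x,R_n\eta)$, so $O_k\psi$ is odd under $R_n$. Differentiate this relation along the boundary. The odd part of $\partial_{x_k}\psi$ is found to be $-r^{-1}O_k\psi$ in the curved directions and zero in the flat ones. Finally, $O_k$ is the Fourier transform of the rotation field $\Omega_k\cdot\nabla_v$.
\end{proof}

We will localize the terms of \eqref{eq:C} as follows.

\begin{lemma}\label{lem:local}
Let $(\chi_\omega)$ be a measurable family of functions of $(x,v)$, and let $K_\omega\ge K$. Suppose $|\partial_v^\beta\chi_\omega|\le K_\omega^{|\beta|}m_\omega$ for $|\beta|\le2$, where $\int m_\omega(x,v)^2\,d\omega\le1$. Then, for $0\le r\le2$,
\[
\int\|\jD{K_\omega}^{-r}\chi_\omega\psi\|^2\,d\omega\lesssim\|\jD K^{-r}\psi\|^2.
\]
The variable $x$ may range over $Q$ or $\partial Q$.
\end{lemma}

\begin{proof}
The adjoint map is $(\psi_\omega)\mapsto\int\chi_\omega\psi_\omega\,d\omega$. It is bounded between the Sobolev spaces of order $r$ for $r=0$ and $r=2$, by the Leibniz rule and Cauchy--Schwarz. Interpolate.
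\end{proof}

\section{Cells and steps}\label{sec:cells}

\subsection{Three scales}
Let $\rho_1\le\rho_2$ be the two smallest distances from $x$ to a scatterer, truncated at $1$. Let $v_n$ be the component of $v$ along the gradient of the distance to a nearest scatterer. For $1/4\le|v|\le4$ put
\[
\gamma=\sqrt{\rho_1}+|v_n|,\qquad\tau=\min(\rho_2,\gamma),\qquad s=\rho_1+\tau|v_n|,\qquad\mu=s/\tau.
\]
Then $\tau,s,\mu$ are the scales of time, length and velocity on which the flow is smooth. The function $s$ tends to zero exactly at corners and tangencies. A \emph{class} is a set on which $s$ and $\mu$ each lie in a given dyadic interval.

\begin{lemma}\label{lem:scales}
\begin{enumerate}
\item[(a)] $\tau\lesssim\mu\lesssim1$. In particular $s\lesssim\mu^2$.
\item[(b)] There is $\epsilon_0>0$ such that $\tau,s,\mu$ change by bounded factors under displacements $|\Delta x|\le\epsilon_0s$, $|\Delta v|\le\epsilon_0\mu$, and under the flow for times at most $\epsilon_0\tau$.
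\item[(c)] The integral of $(s\tau)^{-1}$ over a class is $\lesssim\mathfrak v:=\mu+s/\mu^2$. For fixed $s$, the sum of $\mathfrak v^{1/2}$ over the classes is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\mu\ge\rho_1/\gamma+|v_n|\ge\gamma/2$ and $\rho_1\le\tau$. This gives (a).

In (b), we may assume $\rho_1\le\rho_2/2$, since otherwise $s\asymp\tau\asymp\rho_2$. Both kinds of displacement change $\rho_1,\rho_2,|v_n|$ by $O(\epsilon_0)$ times $s,\tau,\mu$, respectively. If $\mu\le4\gamma$, then $s\lesssim\gamma^2$, and $\gamma$ changes by a small fraction of itself. If $\mu>4\gamma$, then $s\asymp\rho_1$ and $\sqrt{\rho_1}\ge2\tau$, so $\tau=\rho_2$ before and after the displacement. In both cases $\tau$, and then $s$, change by a small fraction.

For (c), note that $\rho_1\le s$ and $|v_n|\le\mu$. The part of the class where $\tau=\rho_2$ has volume $\lesssim s\tau\mu$, by transversality. The part where $\tau=\gamma$ has volume $\lesssim s\mu$, and there $\tau\asymp\mu\asymp\sqrt s$. The sum over $\sqrt s\lesssim\mu\lesssim1$ consists of two geometric series.
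\end{proof}

\subsection{Removing the orbits near singularities}
The next construction adapts \cite{OpenAI26}.

\begin{lemma}\label{lem:cut}
Almost every orbit is regular. Let $f$ be real and invariant, with $|f|\le1$ and support in $\{1\le|v|\le2\}$. For $0<\delta<c<1$ there is a real $u\in C_c^\infty(\mathcal P)$ with $|u|\le1$, supported in $\{s\gtrsim\delta\}$ and at speeds as close to $[1,2]$ as we wish, such that
\begin{equation}\label{eq:u}
\|u-f\|^2\lesssim c,\qquad\|Xu\|^2\lesssim\delta^2/c.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:scales}(c), the function $\tau^{-1}\mathbf 1_{\{s\le C\delta\}}$ has integral $\lesssim\delta$. By (b), its time integral is $\gtrsim1$ during any visit of an orbit to $\{s\le\delta\}$. So the points that visit $\{s\le\delta\}$ within time $T\ge1$ have measure $\lesssim T\delta$. An orbit can be continued as long as $s$ stays away from zero, which proves the first statement.

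Take $T=c/\delta$, and let $T(z)$ be the infimum of $|t|$ such that $s(g^tz)\le\delta$. The function $f\min(1,T(z)/T)$ differs from $f$ on a set of measure $\lesssim c$. Its derivative along $X$ is supported in that set and is at most $1/T$. Mollify it in flow boxes, using a partition of unity.
\end{proof}

\subsection{Steps}
Fix a small constant $\epsilon$, and then $\epsilon_1\ll\epsilon^3$. Cover $\{\rho_1\ge\epsilon s\}$ by \emph{cells} as follows. The cell $B_i$ has a center $(x_i,v_i)$ in this set, and scales $s_i,\tau_i,\mu_i=s_i/\tau_i$ that are powers of two comparable to the scales of its center. It is the ball of radius $\epsilon_1$ in the \emph{cell coordinates}
\[
\bigl((x-x_i)/s_i,\ (v-v_i)/\mu_i\bigr).
\]
In these coordinates time is measured in units of $\tau_i$. By Lemma~\ref{lem:scales}(b), a maximal separated set of centers gives a cover by the half-size cells in which the enlarged cells $\tilde B_i$, of radius $C\epsilon_1$, have bounded overlap. Speed is conserved, so we may ignore cells whose speeds are far from $[1,2]$.

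A function is \emph{uniformly smooth} if each of its derivatives in cell coordinates is bounded independently of the cell. Choose uniformly smooth bump functions $\chi_i$, supported in $B_i$ and equal to one on the half-size cell. The symbol $\tchi$ denotes a uniformly smooth cutoff supported in $\tilde B_i$ and equal to one near the supports of the functions already introduced in that cell. Put
\[
\varrho_i=\frac{\chi_i^2}{\epsilon\tau_i},\qquad\varrho=\sum_i\varrho_i,\qquad\mathsf t(z,t)=\int_0^t\varrho(g^{t'}z)\,dt'.
\]
Fix a smooth $\vartheta\ge0$ supported in $(1,2)$ with $\int\vartheta^2=1$. A \emph{step} is a triple $\alpha=(i,j,t)$, $t>0$, for which
\[
\chi_\alpha(z)=\chi_i(z)\,\chi_j(g^tz)\,\vartheta(\mathsf t(z,t))
\]
is not identically zero. Put $\chi_\alpha^+=\chi_\alpha\circ g^{-t}$. Let $d\alpha$ be $(\epsilon^2\tau_i\tau_j)^{-1}dt$ times counting measure in $i,j$. Using $\mathsf t$ as the variable of integration gives
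\begin{equation}\label{eq:balance}
\int_{\alpha\text{ starts at }i}\chi_\alpha^2\,d\alpha=\varrho_i=\int_{\alpha\text{ ends at }i}(\chi_\alpha^+)^2\,d\alpha,\qquad
\int\!\!\int_0^t\chi_\alpha^2\circ g^{-t'}\,dt'\,d\alpha=m_0,
\end{equation}
with a constant $m_0\in(1,2)$.

Where $\rho_1\lesssim\epsilon s$ we have $|v_n|\asymp\mu$. An orbit therefore crosses this region in time $\lesssim\epsilon\tau$, and every step has $t\asymp\epsilon\tau_i$. During a step only one scatterer is within reach, and by convexity it is hit at most once. A collision is at time distance $\asymp\epsilon\tau_i$ from both ends. If there is none, the orbit stays in $\{\rho_1\gtrsim\epsilon s\}$, since $\rho_1=s$ at an interior minimum of $\rho_1$. As $\epsilon_1\ll\epsilon$, all orbits from $\tilde B_i$ follow the same alternative.

We attach to $\alpha$ the scales $s,\tau,\mu$, the class, and the volume $|B|$ of its first cell. The steps starting or ending at a given cell have total mass $\lesssim1/\tau$. Hence
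\begin{equation}\label{eq:overlap}
\int\mathbf 1_{\tilde B_i}\,d\alpha\lesssim\frac1\tau,\qquad\int_{\text{class}}\frac{|B|}s\,d\alpha\lesssim\mathfrak v.
\end{equation}
The first bound also holds for the cells $g^{t'}\tilde B_i$, if $t'$ is a bounded integer multiple of $\epsilon_1\tau_i$. Reversing time turns steps into steps, and everything we prove for first cells holds for last cells by this symmetry.

\subsection{A step in cell coordinates}

\begin{lemma}\label{lem:step}
On $\tilde B_i$, the map $g^t$ and the function $\chi_\alpha$ are uniformly smooth. In the units of the first cell, and up to a common orthogonal map, $g^t$ takes $(\xi,\eta)$ to $(\xi^+,\eta^+)$, where
\begin{equation}\label{eq:step}
\eta_0=\eta+t_0\xi,\qquad\xi^+=\xi+\Theta\eta_0,\qquad\eta^+=\eta_0+t_1\xi^+,\qquad\Theta=\sum c_{kl}\,\beta_k\otimes\beta_l.
\end{equation}
The data $t_0,t_1,c_{kl},\beta_k$ extend to uniformly smooth functions on $\R^{2d}$ with the following properties. The times $t_0,t_1$ are $\asymp\epsilon$. The matrix $(c_{kl})$ is uniformly positive definite, and $\Theta=O(1)$. The vectors $\beta_k$ depend only on $v$. The brackets of the fields $\beta_k\cdot\nabla_v$ are uniformly smooth combinations of these fields.
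\end{lemma}

\begin{proof}
Without a collision, take $t_0=t_1$ and no $\beta_k$. Otherwise, let $\rho$ be the signed distance to the scatterer. In cell units, $s^{-1}\rho(x+t'v)$ has bounded derivatives, because $\tau^2\lesssim s$. Its derivative in $t'$ is $\asymp-1$. So the collision time $t_0$ is uniformly smooth. The normal $n$ has derivatives $O(\tau)$, and $(v\cdot n)/\mu$ is uniformly smooth and $\asymp-1$. In the original units, the image of $(x,v)$ is
\[
\bigl(x+tv-2(t-t_0)(v\cdot n)n,\ v-2(v\cdot n)n\bigr).
\]
This proves the first statement, and \eqref{eq:kick} gives \eqref{eq:step} with $\Theta$ equal to $\tau$ times \eqref{eq:Theta}.

On a cylinder, freeze $n$ and $e_k$ at one collision of the step, and let $\beta_k=(\tau/\mu)^{1/2}\Omega_k$ with this frozen frame. The identity
\[
(v\cdot n)\bigl((v\cdot e_l)e_k-(v\cdot e_k)e_l\bigr)=(v\cdot e_l)\Omega_k-(v\cdot e_k)\Omega_l
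\]
shows that, for every antisymmetric map $J$ of $L$ with $|J|\le1$, the vector $(\tau/\mu)^{1/2}\mu\,JP_Lv$ is a uniformly smooth combination of the $\beta_k$. Across the cell the true frame turns by $O(\epsilon_1\tau)$, and $\tau\lesssim\mu$. So the true vectors $(\tau/\mu)^{1/2}\Omega_k$ are obtained from the $\beta_k$ by a uniformly smooth matrix close to the identity. The statement on brackets follows in the same way, since a bracket of rotation fields is a rotation field. To extend, multiply all $\beta_k$ by one cutoff in $v$, and extend the other data keeping their bounds.
\end{proof}

From now on the constants may depend on $\epsilon$ and $\epsilon_1$.

\section{A monotone multiplier}\label{sec:monotone}

Fix $c$, a large $\Lambda$, and a function $u$ from Lemma~\ref{lem:cut}. Put
\[
h=\delta/\Lambda,\qquad\hbar=h/s.
\]
Only steps with $s\gtrsim\delta$ see the function $u$, and we discard the others. Thus $\hbar\lesssim1/\Lambda$ is small. We work in the coordinates of the first cell of a step.

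\subsection{The symbols}
Put $\zeta=(\xi,\eta)$ and $q=\xi\cdot\eta$. Let $\kappa:[0,\infty)\to[0,1]$ be smooth, vanish near $0$, and equal $1$ on $[1,\infty)$. Define
\[
a=\frac q{|\eta|}\,\kappa\Bigl(\frac{|\eta|}{\epsilon_1|\xi|}\Bigr),\qquad S_1=\frac q{|\zeta|},\qquad S_2=\frac{|\xi|^2}{|\zeta|},\qquad
b^2=S_1^2+S_2^2=|\xi|^2-\frac{|\xi\wedge\eta|^2}{|\zeta|^2}.
\]
Take the same symbols in the last cell, multiply them by $s_i/s_j$, and pull them back by \eqref{eq:step}. This gives symbols $a^+,S_l^+,b^+$ on all of $\R^{2d}$. With $\sigma=\tau_j/\tau_i\asymp1$, they are given by the formulas above in $(\xi^+,\eta^+)$, except that $\sigma|\xi^+|$ replaces $|\xi|$ inside $\kappa$ and $|\zeta|$, and $S_2^+$ has a factor $\sigma$. Put
\[
W_k=\beta_k\cdot\eta_0,\qquad m=\frac{|\xi|^2+|W|^2}{|\zeta|},\qquad V=a^+-a,\qquad a_\theta=a+\theta V\quad(0\le\theta\le1).
\]
Call a symbol \emph{linear} if it is a combination of the $\xi_k$ and $W_k$ with homogeneous symbols as coefficients. Call it \emph{quadratic} if it is such a combination of their products in pairs.

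\begin{lemma}\label{lem:symbols}
\begin{enumerate}
\item[(i)] $|\zeta|V\gtrsim|\xi\wedge\eta|^2/|\zeta|^2+|W|^2+\sum_k|\beta_k\cdot\xi|^2$.
\item[(ii)] $V$ and $S_l^+-S_l$ are quadratic.
\item[(iii)] $m\lesssim V+a_\theta^2/|\zeta|$, $\ |a|\lesssim b$, and $\ b+b^+\asymp b+m\asymp|a|+V$.
\item[(iv)] $(b^+)^2-b^2$ is a finite sum of products $\mathsf d\,S\,\mathsf d'$ of real linear symbols of orders $1/2$, $1$, $1/2$. Here $\mathsf d$ is one of $|\zeta|^{-3/2}(\xi\wedge\eta)_{kl}$ or $|\zeta|^{-1/2}W_k$, while $|S|\lesssim b+m$ and $\mathsf d'^2\lesssim V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $A(t')$ be the value of $q/|\eta|$ at time $t'$ of the step. In flight its derivative is $|\xi\wedge\eta|^2/|\eta|^3$. At the collision it jumps up by $\Theta\eta_0\cdot\eta_0/|\eta_0|$. We have $a\le A(t_0/2)$. Indeed, either $a=A(0)$, or $|\eta|\le\epsilon_1|\xi|$, and then $A(t_0/2)\ge|\xi|/2$ and $a\le\max(A(0),0)$. In the same way $a^+\ge A(t_0+)$. This gives the first two terms.

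If $|\eta_0|\ge\epsilon_1|\xi|$, the third term follows from $|\eta_0||\beta_k\cdot\xi|\lesssim|\xi||W_k|+|\xi\wedge\eta|$. If not, then $a\le-|\xi|/2$ and $a^+\ge0$, so $V\gtrsim|\zeta|$.

(ii) Where $|\xi|+|W|\gtrsim|\zeta|$, every symbol is quadratic. Where $|\xi|+|W|\ll|\zeta|$, both cutoffs $\kappa$ equal one. There $q$ is linear, the denominators change by linear symbols, and
\begin{equation}\label{eq:q}
q^+-q=t_0|\xi|^2+\Theta\eta_0\cdot\eta_0+t_1|\xi^+|^2
\end{equation}
is quadratic.

(iii) If $|\eta|\ge\epsilon_1|\xi|$, then $|\xi|^2=a^2+|\xi\wedge\eta|^2/|\eta|^2$, and the first inequality follows from (i). Otherwise $a^+\ge|\xi|/2$, so $|\zeta|\lesssim V+|a_\theta|$, and it follows again. By \eqref{eq:q}, $m\lesssim b+b^+$. The remaining comparisons follow from these facts, from (ii), and from the definitions.

(iv) Split the step into a flight, a collision, and a flight during which $\sigma$ also changes. In a flight $\xi$ and $\xi\wedge\eta$ are constant. If the denominator of $b^2$ changes from $N^2$ to $N'^2$, then $b^2$ changes by
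\[
|\xi\wedge\eta|^2\,\frac{N'^2-N^2}{N^2N'^2},
\]
and $N'^2-N^2$ is a combination of the current values of $q$ and $|\xi|^2$. This has the required form. For the second flight, use also $\xi^+\wedge\eta^+=\xi\wedge\eta+\Theta\eta_0\wedge\eta_0$. Let $q_0,b_0$ be the values just before the collision, and $q_0'=q_0+\Theta\eta_0\cdot\eta_0$. At the collision $b^2$ changes by
\[
\frac{(q_0+q_0')\,\Theta\eta_0\cdot\eta_0+(|\xi^+|^2+|\xi|^2-b_0^2)\,(2\xi+\Theta\eta_0)\cdot\Theta\eta_0}{|\xi^+|^2+|\eta_0|^2}.
\]
Each term contains a factor $W_k$ and a factor $W_l$ or $\beta_l\cdot\xi$. Apply (i).
\end{proof}

\subsection{The operators}
We use the Weyl calculus $\Op$ on $\R^{2d}$. Homogeneous symbols are cut off by an even function inside $|\zeta|\le1$. Let $\Psi^r$ denote the operators with symbols in $S^r_{1,0}$, all bounds being uniform in the step, and let $\N=\Op(\langle\zeta\rangle)$. We need two standard facts \cite[Chapter~XVIII]{Hor}. The Fefferman--Phong inequality says that a symbol $p\ge0$ of order $r$ satisfies $\Op(p)\ge-C\N^{r-2}$. A volume-preserving change of variables transforms a Weyl symbol of order $r$ as a function on the cotangent bundle, modulo order $r-2$.

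Let $Z_0=1$, and let $Z_1,Z_2,\dots$ be the vector fields, multiplied by $-i$, with symbols $\xi_k$ and $W_k$. Let $\Psi^{k,r}$ consist of finite sums of products $PZ_{j_1}\cdots Z_{j_k}$ with $P\in\Psi^r$. By Lemma~\ref{lem:step}, the span of the $Z_j$ is closed under brackets. Therefore
\begin{equation}\label{eq:module}
[\Psi^{k,r},\Psi^{k',r'}]\subset\Psi^{k+k'-1,r+r'}.
\end{equation}
The composition formula shows that a linear symbol of order $r$ gives an operator in $\Psi^{1,r-1}$, and a quadratic one an operator in $\Psi^{2,r-2}$. Put
\[
\Z\psi=(\N^{-1/2}Z_j\psi)_j,\qquad\|\psi\|_m=\|\Z\psi\|.
\]
Operators in $\Psi^{1,-1/2}$ are bounded from this norm to $L^2$. Operators in $\Psi^{2,-1}$ are bounded forms for it.

Let $\mathsf V=\Op(V)+C\N^{-1}\in\Psi^{2,-1}$. For $C$ large, Fefferman--Phong gives $\mathsf V\ge\N^{-1}$ and
\begin{equation}\label{eq:Dprime}
\|\Op(\mathsf d')\psi\|^2\lesssim\|\psi\|_V^2:=\ip{\mathsf V\psi}\psi
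\end{equation}
for the symbols $\mathsf d'$ of Lemma~\ref{lem:symbols}(iv). Define
\[
H_\theta=\hbar(\Op(a)+\theta\mathsf V)\in\hbar\Psi^{1,0},\qquad R_\theta=(i-H_\theta)^{-1}.
\]
Lemma~\ref{lem:symbols}(iii), Fefferman--Phong, and the boundedness of $\hbar^{-1}\N^{-1}H_\theta$ give
\begin{equation}\label{eq:mV}
\|\psi\|_m^2\lesssim\|\psi\|_V^2+\hbar^{-1}\|H_\theta\psi\|\,\|\psi\|.
\end{equation}
The commutator of $\N^k$ with a first-order operator has order $k$. Hence the operators $H_\theta$, and the sums of squares in Section~\ref{sec:error}, are essentially self-adjoint. For small $\hbar$, the resolvents we use preserve the Sobolev spaces of order at most $d+10$. This justifies the computations below.

\subsection{Monotonicity along a step}
Put
\[
F(y)=\frac12\Bigl(\arctan y-\frac y{1+y^2}\Bigr),\qquad\varphi(y)=\frac y{1+y^2},\qquad
\Gamma(\psi)=\hbar\int_0^1\|\varphi(H_\theta)\psi\|_V^2\,d\theta.
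\]
Then $F$ is bounded, $F'=\varphi^2$, and $F'(0)=0$.

\begin{proposition}\label{prop:monotone}
For $\hbar$ small,
\begin{gather}
\int_0^1\|R_\theta\psi\|_m^2\,d\theta\lesssim\hbar^{-1}\|\psi\|^2,\label{eq:kato}\\
\ip{(F(H_1)-F(H_0))\psi}\psi=\Gamma(\psi)+O(\hbar^2)\|\psi\|^2.\label{eq:gain}
\end{gather}
\end{proposition}

\begin{proof}
Write $H=H_\theta$ and $r_z=(z-H)^{-1}$. Contour integrals run over the boundary of the region $|\operatorname{Im}z|<(1+|\operatorname{Re}z|)/2$, where $\|r_z\|\lesssim|z|^{-1}$. By \eqref{eq:module}, $\Z H=(H+\hbar T)\Z$ with a matrix $T$ of operators in $\Psi^0$. Hence $\Z r_z=r_z\Z+\hbar r_zT\Z r_z$, and $r_z$ has norm $\lesssim|z|^{-1}$ for $\|\cdot\|_m$ as well. By Cauchy's formula, a function of $H$ that is bounded and holomorphic on the closed region commutes with $\Z$ up to an error $O(\hbar)\|\psi\|_m$. It is therefore bounded for $\|\cdot\|_m$.

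Let $(\Phi,\phi)$ be either $(F,\varphi)$ or $(\arctan,(1+y^2)^{-1/2})$. In both cases $\Phi'=\phi^2$ and $|\phi(z)|\lesssim|z|^{-1}$ on the contour. Computing residues gives
\begin{multline*}
\frac{\Phi(y)-\Phi(y')}{y-y'}-\phi(y)\phi(y')\\
=\frac{(y-y')^2}2\biggl[\Bigl(\frac1{2\pi i}\int\frac{\phi(z)\,dz}{(z-y)(z-y')}\Bigr)^2-\frac1{2\pi i}\int\frac{\Phi(z)\,dz}{(z-y)^2(z-y')^2}\biggr].
\end{multline*}
Interpret $y$ and $y'$ as left and right multiplication by $H$, and apply both sides to $\mathsf V$. The first term on the left gives $\hbar^{-1}\partial_\theta\Phi(H_\theta)$. The factor $(y-y')^2$ gives $[H,[H,\mathsf V]]$, which lies in $\hbar^2\Psi^{2,-1}$ by \eqref{eq:module}. Since $\|r_zr_{z'}\psi\|_m\lesssim\max(|z|,|z'|)^{-1}\|R_\theta\psi\|_m$, the integrals converge, and
\begin{equation}\label{eq:deriv}
\partial_\theta\ip{\Phi(H_\theta)\psi}\psi=\hbar\|\phi(H_\theta)\psi\|_V^2+O(\hbar^3)\|R_\theta\psi\|_m^2.
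\end{equation}
For the second pair, $\|R_\theta\psi\|_m\asymp\|\phi(H_\theta)\psi\|_m$. So \eqref{eq:mV} gives
\[
\|R_\theta\psi\|_m^2\lesssim\|\phi(H_\theta)\psi\|_V^2+\hbar^{-1}\|\psi\|^2.
\]
Integrate \eqref{eq:deriv} in $\theta$, use that $\arctan$ is bounded, and absorb the error. This proves \eqref{eq:kato}. Then \eqref{eq:deriv} for the first pair proves \eqref{eq:gain}.
\end{proof}

The operator $H_0$ is a Fourier multiplier that depends only on the cell $i$. Call it $H^i$. We now compare $H_1$ with $H^j$. Choose nested cutoffs $\chi''$, $\chi'$ around the support of $\chi_\alpha$, and let $\mathsf S\psi=(\chi'\psi)\circ g^{-t}$. By the invariance of Weyl symbols,
\begin{equation}\label{eq:intertwine}
H^j\mathsf S-\mathsf SH_1=\hbar E,\qquad E\text{ is bounded on }L^2,\qquad E\chi''\text{ has order }-1.
\end{equation}

\begin{lemma}\label{lem:chart}
$(F(H^j)\mathsf S-\mathsf SF(H_1))\chi_\alpha=O(\hbar^2)$ on $L^2$.
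\end{lemma}

\begin{proof}
The operator equals $\frac\hbar{2\pi i}\int F(z)\,r_z'Er_z\chi_\alpha\,dz$, where $r_z'$ and $r_z$ are the resolvents of $H^j$ and $H_1$. We have $(1-\chi'')r_z\chi_\alpha=[r_z,\chi'']\chi_\alpha=O(\hbar|z|^{-2})$, which disposes of $E(1-\chi'')$. For $E_1=E\chi''$, both $H^jE_1$ and $E_1H_1$ are $O(\hbar)$. Hence $r_z'E_1r_z=z^{-2}E_1+O(\hbar|z|^{-3})$. The first term contributes nothing, because $F'(0)=0$.
\end{proof}

\subsection{Summing over the steps}
Put
\[
\varepsilon_\alpha=\|\chi_\alpha(u\circ g^t-u)\|,\qquad\mathcal E_\alpha=\Gamma(\chi_\alpha u)+\hbar^2|B|+\varepsilon_\alpha^2.
\]
Cauchy--Schwarz in time and \eqref{eq:balance} give
\begin{equation}\label{eq:eps}
\int\tau^{-1}\varepsilon_\alpha^2\,d\alpha\lesssim\|Xu\|^2.
\end{equation}

\begin{proposition}\label{prop:flux}
$\int\mathcal E_\alpha\,d\alpha\le Mh$.
\end{proposition}

\begin{proof}
The symbol of $F^i=F(H^i)$ has second derivatives $O(\hbar^2)$, because $|F'(\hbar a)|\lesssim\hbar|\zeta|$. Expanding a uniformly smooth cutoff $\chi$ in exponentials expresses $[\chi,[\chi,F^i]]$ through second differences of this symbol. Thus
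\begin{equation}\label{eq:ims}
\chi F^i\chi-\tfrac12(\chi^2F^i+F^i\chi^2)=-\tfrac12[\chi,[\chi,F^i]]=O(\hbar^2).
\end{equation}
So $\ip{F^i\chi u}{\chi u}$ is linear in $\chi^2$, up to $O(\hbar^2|B|)$. By \eqref{eq:balance}, the contributions of the steps starting and ending at each cell cancel:
\[
\int\bigl(\ip{F^j\chi_\alpha^+u}{\chi_\alpha^+u}-\ip{F^i\chi_\alpha u}{\chi_\alpha u}\bigr)\,d\alpha=O\Bigl(\int\hbar^2|B|\,d\alpha\Bigr).
\]
By Lemma~\ref{lem:chart} and \eqref{eq:gain}, the integrand is $\Gamma(\chi_\alpha u)+O(\hbar^2|B|+\varepsilon_\alpha|B|^{1/2})$. By \eqref{eq:overlap} and Lemma~\ref{lem:scales}(c), $\int\hbar^2|B|\,d\alpha\lesssim h^2/\delta$. By \eqref{eq:overlap} and \eqref{eq:eps}, $\int\varepsilon_\alpha|B|^{1/2}d\alpha\lesssim\|Xu\|$. Now use \eqref{eq:u} and $\delta=\Lambda h$.
\end{proof}

\section{The error induced by regularization}\label{sec:error}

\subsection{The regularizing operators}
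We write $S_l$, $S_l^+$ also for the Weyl quantizations of these symbols. For $0\le\lambda\le1$ put
\[
\cL=\hbar^2\sum_lS_l^2,\qquad\cL^+=\hbar^2\sum_l(S_l^+)^2,\qquad
\cL_\lambda=\Bigl(1-\frac{\lambda^2}2\Bigr)\cL+\frac{\lambda^2}2\cL^+,\qquad G_\lambda=(1+\cL_\lambda)^{-1}.
\]
The operator $G_0=G^i$ is a Fourier multiplier depending only on the cell. The operator $G_1=G^\alpha$ treats the two ends of the step symmetrically. Let $\|\psi\|_+^2=\ip{(1+\cL_\lambda)\psi}\psi$, and let $\|\cdot\|_-$ be the dual norm. For $\lambda=0$ we write $\|\cdot\|_{\pm,0}$. Then $\|\psi\|_{+,0}\lesssim\|\psi\|_+$ and $\|\psi\|_-\lesssim\|\psi\|_{-,0}$. We use three rules, uniform in $\lambda$, for $G=G_\lambda$.

\begin{enumerate}
\item[(R1)] If $p$ is a real symbol of order one with $|p|\lesssim b+\lambda m$, then $\hbar\Op(p)$ is bounded from $\|\cdot\|_+$ to $L^2$, and from $L^2$ to $\|\cdot\|_-$. The same holds for $H_\theta$ with $\theta\le\lambda$, and for $\lambda\hbar\Psi^{2,-1}$.
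\item[(R2)] For $D\in\Psi^{1,-1/2}$ we have $\|[D,G]\psi\|_+\lesssim\hbar\|G\psi\|_m$. Hence $\|\Z G\psi\|_+\lesssim\|\Z\psi\|_-$.
\item[(R3)] If $P\in\Psi^0$, or $P=H_\theta$ with $\theta\le\lambda$, then $[P,G]$ is $O(\hbar)$ from $\|\cdot\|_-$ to $\|\cdot\|_+$. Operators in $\Psi^0$ are bounded for $\|\cdot\|_\pm$, and $\|\N^{-1/2}G\psi\|_+\lesssim\|\N^{-1/2}\psi\|_-$.
\end{enumerate}

Rule (R1) is Fefferman--Phong for $C(b^2+\lambda^2(b^+)^2)-p^2\ge0$; see Lemma~\ref{lem:symbols}(iii). For (R2), write $[S^2,D]=2S[S,D]-[S,[S,D]]$, where $S$ is $S_l$ or $S_l^+$. Both commutators on the right lie in $\Psi^{1,-1/2}$, so $\|[\cL_\lambda,D]\psi\|_-\lesssim\hbar\|\psi\|_m$. For (R3), commute $P$ or $\N^{-1/2}$ with each $S$ in the same way. In the case $P=H_\theta$, note that $\Op(a)$ commutes with $S_l$. By Lemma~\ref{lem:symbols}(ii), both $[H_\theta,S_l]$ and $\lambda[H_\theta,S_l^+]$ then lie in $\lambda\hbar\Psi^{2,-1}$, and (R1) applies.

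\subsection{The error along one step}
Let $\mathcal D$ be the list of the operators $\N^{-3/2}(D_x\wedge D_v)_{kl}$ and $\N^{-1/2}Z_j$, where $Z_j$ has one of the symbols $W_k$. These correspond to the last two terms of the energy \eqref{eq:C}. Let $Y=\hbar(P_1S_1+P_2S_2)$ with $P_l\in\Psi^0$, and put
\[
\cT(\phi)=\sum_{D\in\mathcal D}\bigl(\|YD\phi\|_{-,0}+\hbar\|D\phi\|\bigr),\qquad
\cU(\phi)=\|\N^{-1/2}\min(|D_x|,\hbar^{-1})\phi\|+\|\phi\|.
\]

\begin{proposition}\label{prop:local}
Let $\psi'=(G^\alpha-G^i)\psi$ and $\Gamma'=\Gamma(\psi)+\hbar^2\|\psi\|^2$. Then
\begin{gather}
\|\psi'\|_{+,0}^2\lesssim\Gamma',\label{eq:loc1}\\
|\ip{\psi'}{Y\phi}|\lesssim(\hbar\Gamma')^{1/2}\,\cT(\phi)+\hbar^{3/2}\|\psi\|\,\cU(\phi).\label{eq:loc2}
\end{gather}
\end{proposition}

\begin{proof}
We have $G^\alpha-G^i=-\int_0^1\lambda\,G(\cL^+-\cL)G\,d\lambda$, with $G=G_\lambda$. By Lemma~\ref{lem:symbols}(iv) and the composition formula,
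\[
\cL^+-\cL\in\hbar^2\Bigl(\sum D^*SD'+\Psi^{2,-1}+\Psi^0\Bigr),\qquad D\in\mathcal D,\quad D'=\Op(\mathsf d').
\]
Indeed, each subprincipal term is a Poisson bracket of two of the three linear factors times the third, and so belongs to $\Psi^{2,-1}$. With $y=GY\phi$, it follows that
\begin{equation}\label{eq:three}
|\ip{\psi'}{Y\phi}|\lesssim\int_0^1\Bigl(\hbar\sum\|\lambda\hbar SD'G\psi\|\,\|Dy\|+\hbar^2\|G\psi\|_m\|y\|_m\Bigr)d\lambda+\hbar^2\|\psi\|\,\|\phi\|.
\end{equation}
The same bound holds with $Y=1$.

\emph{The factors containing $\psi$.} Let $H=H_\theta$ and $R=R_\theta$, with $\theta=\lambda$ or $\lambda/2$. Writing $\psi=(i-H)R\psi$ and using (R1) and (R2), we get
\begin{equation}\label{eq:Gpsi}
\|G\psi\|_m\lesssim\|\Z\psi\|_-\lesssim\|R\psi\|_m.
\end{equation}
By Lemma~\ref{lem:symbols}(iii), $\lambda|S|\lesssim|a_\lambda|+|a_{\lambda/2}|$. So Fefferman--Phong and (R2) give
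\[
\|\lambda\hbar SD'G\psi\|\lesssim\sum_\theta\|HGD'\psi\|+\hbar\|G\psi\|_m.
\]
Now use the identity
\[
HG=(HGH+G)\,\varphi(H)+[H,G](1+H^2)^{-1}.
\]
The operator $HGH+G$ is bounded by (R1), and $[H,G]=O(\hbar)$ by (R3). Since $\varphi(H)$ is a sum of two resolvents, $\|[\varphi(H),D']\psi\|\lesssim\hbar\|R\psi\|_m$. Also $\|(1+H^2)^{-1}D'\psi\|\lesssim\|R\psi\|_m$. With \eqref{eq:Dprime} we obtain
\[
\|\lambda\hbar SD'G\psi\|\lesssim\sum_\theta\bigl(\|\varphi(H_\theta)\psi\|_V+\hbar\|R_\theta\psi\|_m\bigr).
\]
Integrating this and \eqref{eq:Gpsi} by means of \eqref{eq:kato} yields
\begin{equation}\label{eq:uside}
\int_0^1\|\lambda\hbar SD'G\psi\|^2d\lambda\lesssim\hbar^{-1}\Gamma',\qquad\int_0^1\|G\psi\|_m^2\,d\lambda\lesssim\hbar^{-1}\|\psi\|^2.
\end{equation}

\emph{A first bound for $y$.} By \eqref{eq:module}, $\Z Y=(Y+\hbar T)\Z$ with $T$ a matrix in $\Psi^0$, and likewise for $Y^*$. So (R2) gives $\|GY\phi\|_m\lesssim\|\phi\|_m$. By (R1) and (R2),
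\[
\lambda\hbar\|\Z Y^*G\Z^*\phi\|\lesssim\lambda\hbar\|\Z G\Z^*\phi\|_+\lesssim\lambda\hbar\|\Z\Z^*\phi\|_-\lesssim\|\phi\|.
\]
Thus the adjoint $\lambda\hbar\Z GY\Z^*$ is bounded. Write $\phi=(1+\lambda\hbar\Z^*\Z)\phi_\lambda$. The two bounds give $\|y\|_m\lesssim\|\phi_\lambda\|_m$. By the spectral theorem for $\Z^*\Z$,
\[
\int_0^1\|y\|_m^2\,d\lambda\lesssim\int_0^1\|\phi_\lambda\|_m^2\,d\lambda\le\hbar^{-1}\|\phi\|^2.
\]
For $Y=1$ this bound is part of \eqref{eq:uside}. Hence \eqref{eq:three} is $\lesssim\Gamma'^{1/2}\|\phi\|$ for $Y=1$ and for $Y=\hbar S_l$. This proves \eqref{eq:loc1}.

\emph{A second bound for $y$.} We use $b\le|\xi|\le b+|\xi\wedge\eta|/|\zeta|$. By (R3),
\[
\|\N^{-1/2}y\|_+\lesssim\|\N^{-1/2}Y\phi\|_{-,0}\lesssim\hbar\,\cU(\phi).
\]
Consequently
\[
\|y\|_m\lesssim\sum_{D\in\mathcal D}\|Dy\|+\cU(\phi),\qquad\|\Z\phi\|_{-,0}\lesssim\sum_{D\in\mathcal D}\|D\phi\|+\cU(\phi).
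\]
Commuting $D$ first with $G$ and then with $Y$ gives
\[
\|Dy\|\lesssim\|YD\phi\|_{-,0}+\hbar\|\Z\phi\|_{-,0}+\hbar\|y\|_m.
\]
After absorbing, $\|Dy\|\lesssim\cT(\phi)+\hbar\,\cU(\phi)$ and $\|y\|_m\lesssim\cT(\phi)+\cU(\phi)$. Insert these bounds and \eqref{eq:uside} into \eqref{eq:three}. Since $\hbar^2\|\psi\|^2\le\Gamma'\lesssim\|\psi\|^2$, we obtain \eqref{eq:loc2}.
\end{proof}

\subsection{The regularized function}
Put $\psi_\alpha=\chi_\alpha G^\alpha\chi_\alpha u$, and spread it along its step:
\[
u_0=\int\!\!\int_0^t\psi_\alpha\circ g^{-t'}\,dt'\,d\alpha,\qquad Xu_0=\int(\psi_\alpha-\psi_\alpha\circ g^{-t})\,d\alpha.
\]
Subtract $\frac12\tchi(\chi_\alpha^2G^i+G^i\chi_\alpha^2)\tchi u$ from the first term. Subtract the corresponding expression in $\chi_\alpha^+$ and $G^j$ from the second. Here $\tchi$ depends only on the cell. By \eqref{eq:balance}, these subtractions cancel in the integral. So
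\[
Xu_0=\int(e_\alpha-e_\alpha^+)\,d\alpha,
\]
where $e_\alpha$ and $e_\alpha^+$ are supported in the first and last enlarged cells.

\begin{lemma}\label{lem:source}
We have
\[
e_\alpha=\chi_\alpha(G^\alpha-G^i)\chi_\alpha u+r_\alpha,\qquad\|r_\alpha\|_{+,0}\lesssim\hbar^2|B|^{1/2}+\varepsilon_\alpha,
\]
and $e_\alpha^+$ has the same form for the reversed step. Consequently
\begin{equation}\label{eq:e}
\|e_\alpha\|_{+,0}^2\lesssim\mathcal E_\alpha,\qquad\|\N^{-2}e_\alpha\|\lesssim\hbar^2|B|^{1/2}+\varepsilon_\alpha.
\end{equation}
\end{lemma}

\begin{proof}
The symbol $\mathsf g=(1+\hbar^2b^2)^{-1}$ of $G^i$ satisfies $|\nabla^2\mathsf g|\lesssim\hbar^2\mathsf g$, and $\mathsf g^{-1/2}$ is Lipschitz. So \eqref{eq:ims} holds for $G^i$, as an operator from $L^2$ to $\|\cdot\|_{+,0}$. This gives the formula for $e_\alpha$.

For $e_\alpha^+$, we must also compare $G^\alpha$ with the operator $G'$ of the reversed step. Each first-order operator $S$ in $\cL_1$ has a counterpart $S'$ for the reversed step, and the two satisfy \eqref{eq:intertwine}. Thus $G'\mathsf S-\mathsf SG^\alpha$ is a sum of terms $\hbar^2G'(S'E+ES)G^\alpha$, with bounded coefficients. The part $E\chi''$ contributes $O(\hbar^2)$, because $S'E\chi''$ and $E\chi''S$ are bounded. After multiplication by $\chi_\alpha$ on the right, the part $E(1-\chi'')$ also contributes $O(\hbar^2)$, because $(1-\chi'')G^\alpha\chi_\alpha$ is $O(\hbar)$ from $L^2$ to $\|\cdot\|_+$ by (R3). Finally, $\mathsf S\chi_\alpha u$ differs from $\chi_\alpha^+u$ by $\varepsilon_\alpha$ in $L^2$.

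The first bound in \eqref{eq:e} is \eqref{eq:loc1}. The second follows from $G-1=-\cL_\lambda G$ and $\cL_\lambda\in\hbar^2\Psi^2$.
\end{proof}

The operator $A_K$ is not a classical pseudodifferential operator near $\eta=0$. We therefore move the error away from that region by a short flight. Let $\Pi$ be an even Fourier multiplier of order zero, supported in $|\eta|\le\epsilon_1|\xi|/2$ and equal to one where $|\eta|\le\epsilon_1|\xi|/4$ and $|\zeta|\ge1$. Put $t^*=\epsilon_1\tau_i$. Subtract from $u_0$ the function
\[
\int\!\!\int_0^{t^*}(\tchi\Pi e_\alpha)\circ g^{-t'}\,dt'\,d\alpha,
\]
and correct the terms $e_\alpha^+$ in the symmetric way. Call the result $\tilde u$. In $X\tilde u$, each $e_\alpha$ is replaced by
\begin{equation}\label{eq:pieces}
e_\alpha'=(e_\alpha-\tchi\Pi e_\alpha)+(\tchi\Pi e_\alpha)\circ g^{-t^*}.
\end{equation}
Modulo smoothing operators applied to $e_\alpha$, both terms have their frequencies in $|\eta|\ge\epsilon_1|\xi|/4$.

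Call $\phi$ \emph{admissible} if it is real, lies in $C^2_c(\mathcal P)$, and satisfies $X\phi=0$ in the layer $\{\rho_1<\epsilon^2s\}$. Put
\[
\nn\phi^2=\sup_{K\ge1}\cC_K(\phi)+\sup_{i,\ |t'|\le C\epsilon\tau_i}\frac1{|B_i|}\int_{\tilde B_i}(\phi\circ g^{t'})^2.
\]
All our symbols are even, so $\tilde u$ is real. It is admissible, since the enlarged and shifted cells avoid the layer. The functions $\psi_\alpha$ and $e_\alpha$ have norm $\lesssim|B|^{1/2}$. By \eqref{eq:overlap}, \eqref{eq:e} and Proposition~\ref{prop:flux},
\begin{equation}\label{eq:utilde}
\|\tilde u\|\lesssim1,\qquad\nn{\tilde u}^2\lesssim1+\sup_K\cC_K(\tilde u),\qquad\int\tau|X\tilde u|^2\le Mh,\qquad\|X\tilde u\|\le M.
\end{equation}
The last bound uses $\tau\gtrsim\delta$ on the support. Now let $\delta\to0$ with $c$ and $\Lambda$ fixed. On a compact subset of $\mathcal P$ we have $\hbar\to0$ uniformly. So \eqref{eq:balance}, \eqref{eq:u} and the second bound in \eqref{eq:e} show that
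\begin{equation}\label{eq:weak}
\tilde u-m_0u\rightharpoonup0\quad\text{and}\quad X\tilde u\rightharpoonup0\quad\text{weakly in }L^2.
\end{equation}

\subsection{Localizing the energy of a test function}
For a step with a collision, choose an integer multiple $t^\sharp$ of $\epsilon_1\tau_i$ such that $g^{t^\sharp}\tilde B_i$ has not yet collided and has $\rho_1\asymp\epsilon^3s$. For other steps let $t^\sharp=0$. Put $\phi^\sharp=\phi\circ g^{t^\sharp}$. If $\phi$ is admissible and the step has a collision, then $\phi^\sharp(x,v)=\phi(p,v)$, where $p$ is the collision point.

Let $\mathbf S\phi$ be the family, indexed by all steps and reversed steps, with components
\[
s^{-1/2}\N^{-3/2}\tchi(D_x\wedge D_v)\phi^\sharp,\qquad s^{-1/2}\N^{-1/2}\tchi Z_j\phi^\sharp,\qquad\tau^{1/2}\tchi\phi^\sharp,
\]
where $Z_j$ has one of the symbols $W_k$, and derivatives are in cell coordinates. We regard it as an element of $L^2(d\alpha;L^2)$. It does not depend on $h$.

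\begin{lemma}\label{lem:test}
For admissible $\phi$,
\[
\|\mathbf S\phi\|^2\lesssim\|\phi\|^2+\cC_1(\phi),\qquad\int_{\text{class}}s^{-1}\,\cU(\tchi\phi^\sharp)^2\,d\alpha\lesssim\hbar^{-2/3}\nn\phi^2.
\]
\end{lemma}

\begin{proof}
Free flight preserves $\xi$ and $\xi\wedge\eta$, and changes $\langle\zeta\rangle$ by a bounded factor. So the first component may be estimated on $g^{t^\sharp}\tilde B_i$. In the original variables, its squared norm is
\[
\lesssim s^{-1}(s\mu)^2\mu^{-3}\|\jD{1/\mu}^{-3/2}\tchi(D_x\wedge D_v)\phi\|^2,
\]
and the factor in front equals $\tau$. Apply Lemma~\ref{lem:local} with $d\omega=\tau\,d\alpha$. The third component is bounded by \eqref{eq:overlap}.

For the second, use the variables $(t_0,p,v)$ with $x=p-t_0v$ in the original units. Their Jacobian is $\asymp\mu$. The field $\mu\nabla_v$ at fixed $(t_0,p)$ is uniformly smooth in cell coordinates. So, by interpolation and duality, $\N^{-1/2}$ may be replaced by $\langle\mu D_v\rangle^{-1/2}$. The field $Z_j$ fixes $t_0$ and $p$. By the proof of Lemma~\ref{lem:step}, it acts on $\phi(p,v)$ as a uniformly smooth combination of the fields $(\tau\mu)^{1/2}\Omega_k\cdot\nabla_v$. The scale factors multiply to $s^{-1}\cdot\mu\cdot\mu^{-1}\cdot\tau\mu=1$. The squared norm is therefore
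\[
\lesssim\sum_k\int\|\jD{1/\mu}^{-1/2}\chi_{\alpha,t_0}\,\Omega_k\cdot\nabla_v\phi\|^2_{L^2(\partial Q\times\R^d)}\,dt_0,
\]
where $\chi_{\alpha,t_0}(p,v)$ is $\tchi(p-t_0v,v)$ times a uniformly smooth factor. Since $t_0\lesssim\tau$, Lemma~\ref{lem:local} applies with $d\omega=d\alpha\,dt_0$.

For the last assertion put $R=\hbar^{-4/3}$. Separating the cases $|\eta|\le R$ and $|\eta|>R$ gives
\[
\langle\zeta\rangle^{-1}\min(|\xi|,\hbar^{-1})^2\lesssim\hbar^{-2/3}\bigl(1+R^2|\xi|^2\langle\eta\rangle_R^{-3}\bigr).
\]
Apply this on $g^{t^\sharp}\tilde B_i$. In the original variables, $s^{-1}R^2|\xi|^2\langle\eta\rangle_R^{-3}$ becomes $\tau K^2|\xi|^2\langle\eta\rangle_K^{-3}$ with $K=R/\mu$. This $K$ is constant on the class. Lemma~\ref{lem:local} bounds the integral by the first term of $\cC_K(\phi)$. The terms without derivatives are bounded by \eqref{eq:overlap}.
\end{proof}

\subsection{The accumulated error}
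Let $\mathsf P_h$ act on the component of index $\alpha$ by $\min(1,\hbar\N)$. Then $\|\mathsf P_h\|\le1$, and $\mathsf P_h\to0$ strongly as $h\to0$.

\begin{proposition}\label{prop:pairing}
For admissible $\phi$ and all $K\ge1$,
\begin{equation}\label{eq:pairing}
|\ip{X\tilde u}{A_K\phi}|\le M\Bigl(\|\mathsf P_h\mathbf S\phi\|^2+h^{-1}\!\int\tau|X\phi|^2\Bigr)^{1/2}+\bigl(C\Lambda^{-1/6}+o(1)\bigr)\nn\phi.
\end{equation}
Here $C$ depends only on the table, and $o(1)\to0$ as $\delta\to0$ with $c,\Lambda$ fixed, uniformly in $\phi$ and $K$.
\end{proposition}

\begin{proof}
By symmetry it suffices to estimate $\int\ip{e_\alpha'}{A_K\phi}\,d\alpha$.

\emph{Replacing $A_K$ by a classical operator.} Let $e$ be either term of \eqref{eq:pieces}. We use the cell coordinates, recentered along the flow for the second term. Write $A_K=-\mathcal R\cdot D_x$ with $\mathcal R=D_v\jD K^{-1}$. Let $J$ be a Fourier multiplier of order zero that equals one on $\{|\eta|\le\epsilon_1|\xi|/16\}\cup\{|\zeta|\le1\}$ and is supported in $\{|\eta|\le\epsilon_1|\xi|/8\}\cup\{|\zeta|\le2\}$. Then $\mathcal R(1-J)\in\Psi^0$ uniformly in $K$. Take a cutoff $\chi(x)$, in $x$ alone, equal to one on the support of $\tchi$. Since $\mathcal R$ commutes with it,
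\[
\mathcal Re=\tchi\,\mathcal R(1-J)e+\mathcal R\psi_1+\psi_2,\qquad\psi_1=\chi Je,\qquad\psi_2=(\chi-\tchi)\mathcal R(1-J)e.
\]
Both $\psi_1$ and $\psi_2$ are Schwartz functions whose weighted Sobolev norms are $\lesssim\|\N^{-2}e_\alpha\|$. They are paired with $\mathcal R\nabla_x\phi$ and $\nabla_x\phi$.

Apply Lemma~\ref{lem:local} on one class, with $K\asymp1/\mu$ and with cutoffs in $x$ times $\langle(v-v_i)/\mu\rangle^{-d}$, recentered as above. The first term of \eqref{eq:C} then shows that these pairings contribute at most
\[
C\Bigl(\int_{\text{class}}s^{-1}\|\N^{-2}e_\alpha\|^2\,d\alpha\Bigr)^{1/2}\nn\phi\lesssim\bigl(\hbar^2\mathfrak v^{1/2}+\mu^{-1/2}\|Xu\|\bigr)\nn\phi.
\]
We used \eqref{eq:e} and \eqref{eq:eps}. There are $O(\log^2\delta)$ classes, and $\mu\gtrsim\sqrt\delta$ in each. By \eqref{eq:u}, the total is $(C\Lambda^{-2}+o(1))\nn\phi$. The same bound covers the smoothing terms that arise when we move or drop the cutoffs $\tchi$. Up to these errors,
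\[
\ip{e_\alpha'}{A_K\phi}=h^{-1}\ip{e_\alpha}{Y_1\tchi\phi}+h^{-1}\ip{e_\alpha}{Y_2\tchi(\phi\circ g^{t^*})}.
\]
Here $Y_1$ and $Y_2$ are Fourier multipliers that vanish for $|\zeta|\le1$. For $|\zeta|\ge2$ their symbols are
\[
\hbar(1-\Pi)\frac q{\langle\eta\rangle_{K\mu}}\qquad\text{and}\qquad\hbar\,\Pi\,\frac{q+\epsilon_1|\xi|^2}{\langle\eta+\epsilon_1\xi\rangle_{K\mu}}.
\]
Both have the form $\hbar(P_1S_1+P_2S_2)$, uniformly in $K$.

\emph{Replacing the test functions by $\phi^\sharp$.} Let $\phi_\alpha$ denote $\tchi(\phi-\phi^\sharp)$ or $\tchi(\phi\circ g^{t^*}-\phi^\sharp)$. Integration along the flow gives $\int\|\phi_\alpha\|^2d\alpha\lesssim\int\tau|X\phi|^2$. By \eqref{eq:e}, the replacement costs at most
\[
Ch^{-1}\int\mathcal E_\alpha^{1/2}\|\phi_\alpha\|\,d\alpha\le M\Bigl(h^{-1}\!\int\tau|X\phi|^2\Bigr)^{1/2}.
\]

\emph{The remainder $r_\alpha$.} For every operator $Y$ of our form,
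\begin{equation}\label{eq:highpass}
\|Y\psi\|_{-,0}\lesssim\|\min(1,\hbar\N)\psi\|.
\end{equation}
By Lemma~\ref{lem:source} and \eqref{eq:eps}, the terms containing $r_\alpha$ contribute at most
\[
C\Lambda^{-1}\nn\phi+Ch^{-1}\|Xu\|\,\|\mathsf P_h\mathbf S\phi\|,
\]
and $h^{-1}\|Xu\|\le M$.

\emph{The main term.} Apply \eqref{eq:loc2} to $\chi_\alpha u$ and $\tchi\phi^\sharp$, with $Y=\chi_\alpha Y_1$ or $\chi_\alpha Y_2$. The derivatives of $\tchi$ are supported away from $\chi_\alpha$. Together with \eqref{eq:highpass}, this gives
\[
\cT(\tchi\phi^\sharp)\lesssim s^{1/2}\|(\mathsf P_h\mathbf S\phi)_\alpha\|+\hbar\|\phi^\sharp\|_{L^2(\tilde B_i)}.
\]
The main term of a step is therefore at most a constant times
\[
(\mathcal E_\alpha/h)^{1/2}\|(\mathsf P_h\mathbf S\phi)_\alpha\|+\hbar^{1/2}s^{-1}|B|^{1/2}\bigl(\cU(\tchi\phi^\sharp)+|B|^{1/2}\nn\phi\bigr).
\]
By Proposition~\ref{prop:flux}, the first part integrates to at most $M\|\mathsf P_h\mathbf S\phi\|$. By Lemma~\ref{lem:test} and \eqref{eq:overlap}, the second part integrates over a class to at most $C\hbar^{1/6}\mathfrak v^{1/2}\nn\phi$. Summing over the classes with $s\gtrsim\delta$ gives $C\Lambda^{-1/6}\nn\phi$.
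\end{proof}

\section{Completion of the proof}\label{sec:completion}

\subsection{The two limits}
We prove Theorem~\ref{thm:parallel}. Take a real invariant function bounded by one. Extend it homogeneously of degree zero to the speeds in $[1,2]$, and by zero to the other speeds. Call the result $f$. Fix $c$, and choose $\delta_n\to0$ such that the functions $u_n$ of Lemma~\ref{lem:cut} converge weakly to some $u_\infty$. Then
\begin{equation}\label{eq:close}
\|u_\infty-f\|^2\lesssim c.
\end{equation}
For each large $\Lambda$, let $\tilde u_n^\Lambda$ be the regularization of $u_n$. By \eqref{eq:weak}, it converges weakly to $m_0u_\infty$, whatever the value of $\Lambda$.

Take $\phi=\tilde u_n^\Lambda$ in \eqref{eq:pairing}. The quantity $\sup_K\cC_K(\phi)$ is finite, since $\phi\in C^2_c$. By Proposition~\ref{prop:energy}, Lemma~\ref{lem:test} and \eqref{eq:utilde}, it is at most $M(1+\sup_K\cC_K(\phi))^{1/2}$. Hence
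\begin{equation}\label{eq:apriori}
\nn{\tilde u_n^\Lambda}\le M.
\end{equation}

Write $\cC_1(\phi)=\|\mathbf T\phi\|^2$, where $\mathbf T\phi$ lists the three terms of \eqref{eq:C}. By \eqref{eq:apriori}, $\mathbf T\tilde u_n^\Lambda$ is bounded. Its weak limits are determined by $u_\infty$. For the interior terms this is clear. For the boundary term, note that our functions are constant along orbits in the layer. So their boundary values converge as distributions on the set of nontangential vectors at regular points, to a limit determined by $u_\infty$. Test functions supported in that set are dense in $L^2(\partial Q;H^{1/2}_v)$, because a hyperplane has zero $H^{1/2}$ capacity. Thus $\mathbf T\tilde u_n^\Lambda$ converges weakly to a vector $\mathbf T_\infty$ that does not depend on $\Lambda$.

Fix one value $\Lambda_0$. By Mazur's lemma, there are convex combinations $\phi_k$ of the functions $\tilde u_n^{\Lambda_0}$, $n\ge k$, such that $\phi_k\to m_0u_\infty$ and $\mathbf T\phi_k\to\mathbf T_\infty$ in norm. They are admissible and satisfy
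\[
\nn{\phi_k}\le M_0,\qquad\int\tau|X\phi_k|^2\to0,\qquad X\phi_k\rightharpoonup0,
\]
where $M_0$ does not involve $\Lambda$. By Lemma~\ref{lem:test}, $\mathbf S\phi_k$ converges in norm to some $\mathbf S_\infty$.

Now let $\Lambda$ be any large number. Polarizing Proposition~\ref{prop:energy} gives
\[
-\ip{\mathbf T\tilde u_n^\Lambda}{\mathbf T\phi_k}=\ip{X\tilde u_n^\Lambda}{A_1\phi_k}+\ip{A_1\tilde u_n^\Lambda}{X\phi_k}.
\]
Let $k\to\infty$ with $n$ fixed. The last term tends to zero, and \eqref{eq:pairing} yields
\[
|\ip{\mathbf T\tilde u_n^\Lambda}{\mathbf T_\infty}|\le M\|\mathsf P_{h_n}\mathbf S_\infty\|+\bigl(C\Lambda^{-1/6}+o(1)\bigr)M_0.
\]
Next let $n\to\infty$. Since $\mathsf P_{h_n}\to0$ strongly, we get $\|\mathbf T_\infty\|^2\le C\Lambda^{-1/6}M_0$. Letting $\Lambda\to\infty$ shows that $\mathbf T_\infty=0$.

In particular $\nabla_xu_\infty=0$. As $Q$ is connected, $u_\infty$ depends only on $v$. By \eqref{eq:close} with $c\to0$, so does $f$. This proves Theorem~\ref{thm:parallel}.

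\subsection{Irreducible tables}
We prove Theorem~\ref{thm:main}. Let $f$ be a bounded invariant function. By Theorem~\ref{thm:parallel}, $f=f(v)$. Invariance across collisions gives $f\circ R_n=f$ for the normal at almost every regular point. So $f$ is invariant under the closed group $\mathcal G$ generated by the reflections at all regular points.

The normals of a curved face fill an open subset of the unit sphere of its base $L$. Their reflections generate a dense subgroup of $O(L)$. Let $E$ be a maximal subspace containing $L$ with $O(E)\subset\mathcal G$. If $E\ne\R^d$, irreducibility provides a normal $n\notin E\cup E^\perp$. Then $E$ and $R_nE$ are distinct hyperplanes of $E+\R n$, and $\mathcal G$ contains both of their orthogonal groups. Since $\mathfrak{so}(k)$ is a maximal subalgebra of $\mathfrak{so}(k+1)$ for $k\ge2$, it contains $O(E+\R n)$. This contradicts maximality. Hence $\mathcal G=O(d)$, and $f$ is constant on the unit sphere.

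The flow is therefore ergodic. By Theorem~\ref{thm:rank}, almost every orbit is sufficient. By Theorem~\ref{thm:cited}, the flow is completely hyperbolic and Bernoulli.

\subsection{Hard balls}
We prove Theorem~\ref{thm:balls}. Multiply the position of each ball by the square root of its mass. The system becomes a billiard in a bounded table $Q\subset\R^{\nu N}$. Each ball and wall define a half-space. Each pair of balls $i,j$ defines a cylinder whose base $L_{ij}$ has dimension $\nu$.

The corners are transversal. Indeed, the normal of a pair involves exactly those two balls, and the normal of a wall involves exactly one ball. Two normals could thus be parallel only if a ball touched two opposite parallel walls at once, and then $Q$ would be empty.

Join two balls when they touch at a regular boundary point of $Q$. By assumption this graph is connected, so there is a curved face. Suppose that all normals lie in $E\cup E^\perp$. For each edge, $L_{ij}$ lies in $E$ or in $E^\perp$. The bases of adjacent edges are not orthogonal, so they all lie in the same one, say $E$. Together they span the space of velocities with zero total momentum. No wall normal is orthogonal to that space, so the wall normals lie in $E$ too. The component of the velocity in $E^\perp$ is then conserved. Since $Q$ is bounded, $E^\perp=0$. The table is irreducible, and Theorem~\ref{thm:main} applies.

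\begin{thebibliography}{99}

\bibitem{BCST02} P.~B\'alint, N.~Chernov, D.~Sz\'asz and I.~P.~T\'oth, \emph{Multi-dimensional semi-dispersing billiards: singularities and the fundamental theorem}, Ann. Henri Poincar\'e 3 (2002).

\bibitem{BT04} P.~B\'alint and S.~Troubetzkoy, \emph{Ergodicity of two hard balls in integrable polygons}, Nonlinearity 17 (2004).

\bibitem{BBE85} W.~Ballmann, M.~Brin and P.~Eberlein, \emph{Structure of manifolds of nonpositive curvature. I}, Ann. of Math. 122 (1985).

\bibitem{CH96} N.~Chernov and C.~Haskell, \emph{Nonuniformly hyperbolic K-systems are Bernoulli},Ergodic Theory Dynam. Systems 16 (1996).

\bibitem{FM25} G.~Forni and N.~Moll, preprint on the geodesic flow of flat surfaces with cone points (2025), as cited in \cite{RHRHW,OpenAI26}.

\bibitem{GK80} V.~Guillemin and D.~Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology 19 (1980).

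\bibitem{HMV04} A.~Hassell, R.~Melrose and A.~Vasy, \emph{Spectral and scattering theory for symbolic potentials of order zero}, Adv. Math. 181 (2004).

\bibitem{Hor} L.~H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem{IP22} J.~Ilmavirta and G.~P.~Paternain, \emph{Broken ray tensor tomography with one reflecting obstacle}, arXiv:1805.04947.

\bibitem{IS16} J.~Ilmavirta and M.~Salo, \emph{Broken ray transform on a Riemann surface with a convex obstacle}, arXiv:1403.5131.

\bibitem{JLT22} P.-E.~Jabin, H.-Y.~Lin and E.~Tadmor, \emph{Commutator method for averaging lemmas}, Anal. PDE 15 (2022).

\bibitem{Kato68} T.~Kato, \emph{Smooth operators and commutators}, Studia Math. 31 (1968).

\bibitem{KS86} A.~Katok and J.-M.~Strelcyn, \emph{Invariant manifolds, entropy and billiards; smooth maps with singularities}, Lecture Notes in Math. 1222, Springer, 1986.

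\bibitem{KSS90} A.~Kr\'amli, N.~Sim\'anyi and D.~Sz\'asz, \emph{A ``transversal'' fundamental theorem for semi-dispersing billiards}, Comm. Math. Phys. 129 (1990).

\bibitem{Lef26} T.~Lefeuvre, \emph{On the singular set of the geodesic flow on nonpositively curved surfaces}, arXiv:2610.16612.

\bibitem{OpenAI26} OpenAI, \emph{Ergodicity of triangular billiards with an irrational angle}, preprint (2026), \url{https://github.com/openai/math}.

\bibitem{OW98} D.~Ornstein and B.~Weiss, \emph{On the Bernoulli nature of systems with some hyperbolic structure}, Ergodic Theory Dynam. Systems 18 (1998).

\bibitem{RHRHW} F.~Rodriguez Hertz, J.~Rodriguez Hertz and W.~Wu, \emph{Ergodicity of the geodesic flow on nonpositively curved surfaces}, arXiv:2610.27697.

\bibitem{Sim99} N.~Sim\'anyi, \emph{Ergodicity of hard spheres in a box}, Ergodic Theory Dynam. Systems 19 (1999).

\bibitem{Sim02} N.~Sim\'anyi, \emph{The complete hyperbolicity of cylindric billiards}, Ergodic Theory Dynam. Systems 22 (2002).

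\bibitem{Sim04} N.~Sim\'anyi, \emph{Proving the ergodic hypothesis for billiards with disjoint cylindric scatterers}, Nonlinearity 17 (2004).

\bibitem{Sim13} N.~Sim\'anyi, \emph{Singularities and non-hyperbolic manifolds do not coincide}, Nonlinearity 26 (2013).

\bibitem{Sim15} N.~Sim\'anyi, \emph{Further developments of Sinai's ideas: the Boltzmann--Sinai hypothesis}, arXiv:1512.08272.

\bibitem{SS99} N.~Sim\'anyi and D.~Sz\'asz, \emph{Hard ball systems are completely hyperbolic}, Ann. of Math. 149 (1999).

\bibitem{SS00} N.~Sim\'anyi and D.~Sz\'asz, \emph{Non-integrability of cylindric billiards and transitive Lie group actions}, Ergodic Theory Dynam. Systems 20 (2000).

\bibitem{Sinai63} Ya.~G.~Sinai, \emph{On the foundations of the ergodic hypothesis for a dynamical system of statistical mechanics}, Dokl. Akad. Nauk SSSR 153 (1963).

\bibitem{Sinai70} Ya.~G.~Sinai, \emph{Dynamical systems with elastic reflections}, Russian Math. Surveys 25 (1970).

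\bibitem{SC87} Ya.~G.~Sinai and N.~I.~Chernov, \emph{Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls}, Russian Math. Surveys 42 (1987).

\bibitem{Szasz94} D.~Sz\'asz, \emph{The K-property of ``orthogonal'' cylindric billiards}, Comm. Math. Phys. 160 (1994).

\bibitem{Szasz17} D.~Sz\'asz, \emph{Multidimensional hyperbolic billiards}, arXiv:1701.02955.

\bibitem{Woj85} M.~Wojtkowski, \emph{Invariant families of cones and Lyapunov exponents}, Ergodic Theory Dynam. Systems 5 (1985).

\end{thebibliography}
\end{document}
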